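\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[numbers]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cns}{c_{\rm NS}}

\title{Large deviations for the nodal count of the Bargmann--Fock field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
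We prove that the number of nodal domains of the planar Bargmann--Fock field in a large square satisfies a full Large Deviation Principle (LDP), with the area as speed. The rate function is convex, finite on $[0,\infty)$, superlinear, and zero only at the Nazarov--Sodin constant. In particular, the nodal count concentrates exponentially from above as well as from below. The main step is a bound on all exponential moments of the nodal count. It rests on an interpolation argument, which converts many shallow nodal domains into many almost independent constraints on the field.
\end{abstract}

\section{Introduction}

On large scales, the topology of the zero set of a smooth stationary Gaussian field obeys a law of large numbers. Let $f$ be the planar \emph{Bargmann--Fock field}, the centered Gaussian field on $\R^2$ with covariance
\[
\E[f(x)f(y)]=e^{-|x-y|^2/2}.
\]
It is the local limit of Kostlan's random real plane curves. A \emph{nodal domain} is a connected component of $\{f\neq0\}$, and we write $N_n$ for the number of nodal domains contained in $(0,n)^2$. Almost surely, $N_n$ is also the number of components of $\{f=0\}$ contained in that square, because each closed nodal line is the outer boundary of exactly one domain. Nazarov and Sodin~\citep{NS16} proved that $N_n/n^2$ converges to a constant $\cns>0$. The cost of any other density is measured by
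\[
\underline J_A:=\liminf_{n\to\infty}\frac1{n^2}\log\P\Big(\frac{N_n}{n^2}\in A\Big)
\quad\mbox{and}\quad
\overline J_A:=\limsup_{n\to\infty}\frac1{n^2}\log\P\Big(\frac{N_n}{n^2}\in A\Big).
\]
The nodal count satisfies the \emph{Large Deviation Principle} (LDP) with a lower semicontinuous rate function $I$ if
\begin{equation}\label{eq:LDP}
-\inf_{x\in{\rm int}(A)}I(x)\le\underline J_A\le\overline J_A\le-\inf_{x\in{\rm cl}(A)}I(x)
\quad\mbox{for all Borel sets }A\subset\R.
\end{equation}

The first exponential bounds for nodal counts are due to Nazarov and Sodin~\citep{NS09}, who treated random spherical harmonics. Related ensembles were studied by Rozenshein~\citep{Roz} and Priya~\citep{Pri}. These bounds are exponential in the side length rather than the area, and for Laplace eigenfunctions the Faber--Krahn inequality rules out small domains. For the Bargmann--Fock field, Rivera and Vanneuville~\citep{RV} proved concentration from below, and Beliaev, Muirhead and Rivera~\citep{BMR} extended this to general additive topological functionals. Both results concern the lower tail only. Beliaev, McAuley and Muirhead~\citep{BMM} obtained a central limit theorem. The results of Gass and Stecconi~\citep{GS} and Ancona and Letendre~\citep{AL} imply that all polynomial moments of $N_n$ are finite. On the line, exponential concentration of the number of zeros is due to Basu, Dembo, Feldheim and Zeitouni~\citep{BDFZ}. To our knowledge, it has remained open in the plane whether the upper tail of $N_n$ is exponentially small in the area, whether an LDP holds, and even whether $N_n$ has an exponential moment.

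The difficulty is that a small region may carry arbitrarily many very shallow domains. Polynomial approximation shows that a unit square typically contains at most $Ct^2$ domains on which $|f|$ exceeds $e^{-t}$; see~\citep{Yom,BPPPSS} for estimates of this kind. So $m$ domains force a critical value of size $e^{-c\sqrt m}$, which suggests only a tail bound of that order. The rarefaction of Kostlan curves with many components~\citep{GW,DL} is on this square root scale as well. Large deviations require a cost which is at least linear in $m$.

In this article, we answer the three questions above. Let $M_x$ be the number of nodal domains which meet the unit square $x+[0,1]^2$. In Theorem~\ref{thm:moments} we show that for every $\lambda>0$ there is $C_\lambda<\infty$ with
\[
\E\exp\Big(\lambda\sum_{x\in S}M_x\Big)\le e^{C_\lambda|S|}\quad\mbox{for all finite }S\subset\Z^2.
\]
The proof uses many degenerate points at once. Suppose that $f$ has $m$ domains of height about $e^{-t}$ in a square of side $\sqrt t$. A B\'ezoutian determinant yields Lagrange polynomials for one point from each domain, with degree $Ct$ and norm $e^{Ct}$. This is too expensive to be used directly. However, we show that a subset of about $t^{-2/3}m$ points can be interpolated with degree $t/100$ and norm $e^{t/100}$. Each of these points then costs a factor $e^{-ct}$ in probability, so that the total cost is at least $ct^{1/3}m$.

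From the moment bound we deduce in Theorem~\ref{thm:LDP} that \eqref{eq:LDP} holds with a convex rate function $I$. In Theorem~\ref{thm:rate} we show that $I$ is the convex conjugate of
\[
\Lambda(\lambda):=\lim_{n\to\infty}\frac1{n^2}\log\E e^{\lambda N_n},
\]
that it is finite on $[0,\infty)$, and that $\cns$ is its only zero. In particular, for every $\gamma>0$ there is $c_\gamma>0$ such that $\P(|N_n/n^2-\cns|\ge\gamma)\le e^{-c_\gamma n^2}$ for all large $n$.

The paper is organized as follows. Section~\ref{sec:field} collects Gaussian estimates. Section~\ref{sec:interp} contains the deterministic interpolation argument, and Section~\ref{sec:moments} the exponential moment bound. We prove the LDP in Section~\ref{sec:LDP} and describe the rate function in Section~\ref{sec:rate}.

\section{The Bargmann--Fock field}\label{sec:field}

The letters $c,C$ denote positive absolute constants, which may change from line to line. Further dependence is shown by subscripts. Around every $x\in\R^2$, the field has an expansion
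\begin{equation}\label{eq:series}
f(x+u)=e^{-|u|^2/2}\sum_{\alpha\in\N_0^2}a_\alpha(x)\frac{u^\alpha}{\sqrt{\alpha!}}
\end{equation}
with i.i.d.\ standard Gaussian coefficients $a_\alpha(x)$. Its Cameron--Martin space $\mathcal H$ consists of the functions of this form with square summable coefficients. The norm $\|\cdot\|_{\mathcal H}$ is the $\ell^2$-norm of the coefficients, for any choice of $x$. We put
\[
T_x:=\Big(\sum_\alpha2^{-|\alpha|}a_\alpha(x)^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, the entire extension of $f$ satisfies
\begin{equation}\label{eq:growth}
|f(x+z)|\le T_x\,e^{2|z|^2}\quad\mbox{for all }z\in\C^2.
\end{equation}
Hence the derivatives of $f$ up to order two are at most $CT_x$ within distance one of $U_x:=x+[0,1]^2$.

\begin{definition}
A family $(Y_x)_{x\in\Z^2}$ of non-negative random variables is \emph{tame} if for every $\lambda>0$ there is $C_\lambda$ such that $\E\exp(\lambda\sum_{x\in S}Y_x)\le e^{C_\lambda|S|}$ for all finite $S\subset\Z^2$.
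\end{definition}

Finite sums of tame families are tame by H\"older's inequality. We also recall that a non-negative quadratic form $Q$ in independent standard Gaussian variables, with operator norm at most $\sigma$, satisfies
\begin{equation}\label{eq:quad}
\E e^{Q/(4\sigma)}\le e^{\E[Q]/(2\sigma)}.
\end{equation}
This follows by diagonalization from $(1-2a)^{-1/2}\le e^{2a}$ for $0\le a\le1/4$.

\begin{lemma}\label{lem:T}
For every finite $S\subset\Z^2$, we have $\E\exp(c\sum_{x\in S}T_x^2)\le e^{C|S|}$. In particular, $(T_x)$ is tame.
\end{lemma}
\begin{proof}
Define $T_x(h)$ for $h\in\mathcal H$ by the same formula as $T_x$. The monomials are orthogonal for rotation invariant Gaussian weights on $\C^2$, which gives
\begin{align*}
\|h\|_{\mathcal H}^2&=\pi^{-2}\iint|h(u+iv)|^2e^{-2|v|^2}\,du\,dv,\\
T_x(h)^2&=4\pi^{-2}\iint|h(u+iv)|^2e^{-|u-x|^2-3|v|^2}\,du\,dv.
\end{align*}
Thus $\sum_{x\in\Z^2}T_x(h)^2\le C\|h\|^2_{\mathcal H}$. Since $\E T_x^2=4$, the claim follows from \eqref{eq:quad}.
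\end{proof}

The \emph{jet} of a function $h$ at $y$ is the vector $(h(y),\nabla h(y))\in\R^3$.

\begin{lemma}\label{lem:jets}
There is $L\in\N$ with the following property. For any finite set of points at mutual distance at least $L$, the joint covariance matrix of the jets of $f$ has its spectrum in $[1/2,3/2]$.
\end{lemma}
\begin{proof}
The jet at one point is a standard Gaussian vector, and covariances between jets at distance $\rho$ are at most $C(1+\rho^2)e^{-\rho^2/2}$. For large $L$, Gershgorin's theorem applies.
\end{proof}

Domains which cross the unit grid are controlled by Jensen's formula, as in \citep{BDFZ}.

\begin{lemma}\label{lem:edges}
Let $e$ be a coordinate vector, and let $Z_x$ be the number of zeros of $f$ on the segment $[x,x+e]$. Then $(Z_x)$ is tame.
\end{lemma}
\begin{proof}
For $\rho\ge2$, Jensen's formula and \eqref{eq:growth} give
\[
Z_x\log\rho\le2\rho^2+T_x+\log(1/|f(x)|).
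\]
Given $\lambda$, choose $\rho$ so large that $\theta:=\lambda/\log\rho\le1/(4L^2)$. By Lemma~\ref{lem:T} and the Cauchy--Schwarz inequality, it suffices to show that $\E\prod_{x\in S}|f(x)|^{-2\theta}\le C^{|S|}$. Split $S$ into its $L^2$ residue classes modulo $L$ and apply H\"older's inequality, which raises the exponent to $2\theta L^2\le1/2$. On a class with $p$ points, the values of $f$ have a density bounded by $C^pe^{-|u|^2/3}$, due to Lemma~\ref{lem:jets}. The claim follows by integration.
\end{proof}

\section{Interpolation on nodal domains}\label{sec:interp}

This section is deterministic. From now on $\eps:=1/100$, and $t$ is a real parameter which exceeds a sufficiently large absolute constant. The \emph{height} of a bounded nodal domain is the maximum of $|f|$ on it.

For a real polynomial $P$ in two variables, $\|P\|$ is the Euclidean norm of its coefficients. It is at most the supremum of $|P|$ on the unit polydisc of $\C^2$, and $|P|\le(\deg P+1)\|P\|$ on $[-1,1]^2$. We use Gelfond's inequality \citep[Lemma 1.6.11]{BG} in the form
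\begin{equation}\label{eq:gelfond}
\|P_1\|\cdots\|P_k\|\le e^{C\deg(P_1\cdots P_k)}\,\|P_1\cdots P_k\|,
\end{equation}
where $C$ does not depend on $k$.

\subsection{Lagrange polynomials of large degree}

The polynomials in the next lemma are the classical B\'ezoutians of a gradient map.

\begin{lemma}\label{lem:bezout}
Suppose that $T_{x_0}\le e^t$. Let $\Omega_1,\dots,\Omega_m$ be distinct nodal domains of height larger than $e^{-2t}$, contained in $x_0+[-\sqrt t,\sqrt t]^2$. Then there are points $x_i=x_0+2\sqrt t\,y_i\in\Omega_i$ with $|\nabla f(x_i)|\le e^{-t}$, and polynomials $\ell_i$ such that
\begin{equation}\label{eq:lagrange}
\ell_i(y_j)=\delta_{ij},\qquad\deg\ell_i\le C_1t,\qquad\|\ell_i\|\le e^{C_1t},
\end{equation}
where $C_1\ge1$ is an absolute constant. In particular, $m\le Ct^2$.
\end{lemma}
\begin{proof}
Put $G(y):=f(x_0+2\sqrt t\,y)$. By \eqref{eq:growth}, $|G|\le e^{65t}$ on the polydisc of radius two. Let $P$ be the Taylor polynomial of $G$ of degree $\lfloor200t\rfloor$. By Cauchy's estimates, $|G-P|$ and $|\nabla(G-P)|$ are at most $e^{-3t}$ on $[-1,1]^2$. Moreover, the second derivatives of $P$ are at most $Ce^{65t}$ on the unit polydisc.

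By the area formula, the image under $\nabla P$ of the set
\[
\big\{y\in[-1,1]^2\colon|\det\nabla^2P(y)|\le e^{-7t}\big\}
\]
has area at most $4e^{-7t}$. So we can choose $v\in\R^2$ outside this image with $|v|\le e^{-3t}$. On $[-1,1]^2$, the function $P(y)-v\cdot y$ differs from $G$ by less than $e^{-2t}/2$. Since $G$ vanishes on the boundary of each rescaled domain, $P(y)-v\cdot y$ has a local extremum $y_i$ inside it. Then
\[
\nabla P(y_i)=v,\qquad|\det\nabla^2P(y_i)|>e^{-7t},\qquad|\nabla G(y_i)|\le2e^{-3t}.
\]
Consider the matrix polynomial
\[
A_i(y):=\int_0^1\nabla^2P\big(y_i+\tau(y-y_i)\big)\,d\tau.
\]
For $j\ne i$, we have $A_i(y_j)(y_j-y_i)=\nabla P(y_j)-\nabla P(y_i)=0$, so $\det A_i(y_j)=0$. Hence $\ell_i:=\det A_i/\det\nabla^2P(y_i)$ satisfies \eqref{eq:lagrange}. The $\ell_i$ are linearly independent, which gives the bound on $m$.
\end{proof}

\subsection{Reduction of the degree}

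The next lemma says that a set as in \eqref{eq:lagrange} cannot be approximately determined, in small degree, by too few points.

\begin{lemma}\label{lem:rank}
Let $y_1,\dots,y_m\in[-1,1]^2$ admit polynomials as in \eqref{eq:lagrange}. Let $Z\subset\R^2$ be a set of $p\ge1$ points such that every polynomial $g$ of degree at most $\eps t$ which vanishes on $Z$ satisfies
\begin{equation}\label{eq:small}
|g(y_i)|\le2e^{-\eps t}\|g\|\quad\mbox{for }i=1,\dots,m.
\end{equation}
Then $m\le Ct^{2/3}p$.
\end{lemma}
\begin{proof}
Put $D:=\lfloor C_1t\rfloor$, so that $m\le(D+1)^2$. We begin with two observations.

First, let $V$ be a space of polynomials which contains all $\ell_i$. Let $E\subset V$ be a subspace with $|P(y_i)|\le e^{-2C_1t}\|P\|$ for all $P\in E$ and all $i$. If $P=\sum c_i\ell_i$ lies in $E$, then $\max|c_i|\le me^{-C_1t}\max|c_i|$, and so $P=0$. Therefore
\begin{equation}\label{eq:codim}
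m\le\dim V-\dim E.
\end{equation}

Second, let $g$ satisfy \eqref{eq:small} and $\|g\|=1$. If $\deg(g^kQ)\le D$, then \eqref{eq:gelfond} yields
\begin{equation}\label{eq:multiples}
|(g^kQ)(y_i)|\le(2e^{-\eps t})^k(D+1)e^{CD}\|g^kQ\|\le e^{-3C_1t}\|g^kQ\|,
\end{equation}
provided that $k$ is a sufficiently large absolute constant. We fix such a $k$.

We claim that $m\le Ct\sqrt p$. Put $j:=\lceil\sqrt{2p}\rceil$. If $kj>D$ or $j>\eps t$, the claim follows from $m\le(D+1)^2$. Otherwise, a dimension count gives a polynomial $g$ with $\|g\|=1$ and $\deg g\le j$ which vanishes on $Z$. Let $V$ be the space of polynomials of degree at most $D$, and let $E:=\{g^kQ\colon\deg Q\le D-kj\}$. By \eqref{eq:codim} and \eqref{eq:multiples}, we get $m\le kj(D+1)$, which proves the claim.

Next, we claim that $m\le Cp^2$. As before, we may assume that $kp\le D$ and $p\le\eps t$. For $r=1,2$, let $g_r$ be a univariate polynomial of degree $p$ and norm one which vanishes at the $r$-th coordinates of the points of $Z$. Let $W$ be the Euclidean space of univariate polynomials of degree at most $D$. The multiples of $g_r^k$ form a subspace $E_r\subset W$ of codimension $kp$. We take
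\[
V:=W\otimes W\quad\mbox{and}\quad E:=(E_1^\perp\otimes E_2^\perp)^\perp,
\]
so that $E$ has codimension $(kp)^2$. Evaluation at $y_i$ is represented by a tensor $v_1\otimes v_2$ with $\|v_r\|\le\sqrt{D+1}$. By \eqref{eq:multiples}, the projection of $v_r$ onto $E_r$ has norm at most $e^{-3C_1t}$. So the projection of $v_1\otimes v_2$ onto $E$ has norm at most $2\sqrt{D+1}\,e^{-3C_1t}\le e^{-2C_1t}$. Now \eqref{eq:codim} gives $m\le(kp)^2$.

Combining the two claims, we obtain $m\le C(t\sqrt p)^{2/3}(p^2)^{1/3}=Ct^{2/3}p$.
\end{proof}

\begin{definition}
A finite set $Z\subset\R^2$ is \emph{$t$-interpolating} if for every $z\in Z$ there is a real polynomial $g_z$ of degree at most $\eps t$, bounded by $e^{2\eps t}$ on the unit polydisc, such that
\[
g_z\big((z'-z)/\sqrt t\big)=\delta_{zz'}\quad\mbox{for all }z'\in Z.
\]
\end{definition}

By linear independence, a $t$-interpolating set has at most $t^2$ points.

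\begin{proposition}\label{prop:select}
In the setting of Lemma~\ref{lem:bezout}, there is a $t$-interpolating set $Z\subset e^{-t/2}\Z^2$ with $|Z|\ge ct^{-2/3}m$, each point of which is within distance $e^{-t/2}$ of some $x_i$.
\end{proposition}
\begin{proof}
We may assume that $m\ge1$. Round each $x_i$ to a nearest point of $e^{-t/2}\Z^2$. Let $Y\subset[-1,1]^2$ be the set of rounded points in the coordinate $y=(x-x_0)/(2\sqrt t)$. In the Euclidean space of polynomials of degree at most $\eps t$, let $e_y$ represent evaluation at $y$. As in the construction of Fekete points, we choose $Z\subset Y$ to maximize
\[
e^{2\eps t|Z|}\det\big(\langle e_z,e_{z'}\rangle\big)_{z,z'\in Z}.
\]
Since $\|e_y\|\ge1$, the set $Z$ is non-empty.

Adding a point does not increase this quantity. Hence every $e_y$ with $y\in Y$ is within distance $e^{-\eps t}$ of the span of $(e_z)_{z\in Z}$. So a polynomial $g$ of degree at most $\eps t$ which vanishes on $Z$ satisfies $|g|\le e^{-\eps t}\|g\|$ on $Y$. Rounding changes its values by at most $Ct^2e^{-t/2}\|g\|$, so \eqref{eq:small} holds. Lemma~\ref{lem:rank} gives $|Z|\ge ct^{-2/3}m$.

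Removing a point does not increase the quantity either. Hence each $e_z$ with $z\in Z$ has distance at least $e^{-\eps t}$ from the span of the others. So there is a polynomial $g$ with $\deg g\le\eps t$ and $\|g\|\le e^{\eps t}$ which equals one at $z$ and zero on $Z\setminus\{z\}$. On the unit polydisc, $g_z(w):=g(z+w/2)$ is bounded by $(\eps t+1)(3/2)^{\eps t}e^{\eps t}\le e^{2\eps t}$. Thus $Z$ is $t$-interpolating in the original coordinates.
\end{proof}

\section{Exponential moments of the nodal count}\label{sec:moments}

Tile the plane by squares of side $\lfloor\sqrt t\rfloor$ with integer corners, which we call \emph{blocks}. We color them with $A^2$ colors, according to their index in $\Z^2$ modulo a large absolute constant $A$. A point $z$ is called \emph{flat} if
\[
|f(z)|\le e^{-t+3\eps t}\quad\mbox{and}\quad|\nabla f(z)|\le e^{-t/2+3\eps t}.
\]
For a block $B$, let $p_B$ be the largest size of a $t$-interpolating set of flat points of $e^{-t/2}\Z^2$ within distance one of $B$.

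\begin{lemma}\label{lem:cost}
For every finite family $\mathcal B$ of blocks of the same color,
\[
\E\exp\Big(\frac t4\sum_{B\in\mathcal B}p_B\Big)\le e^{|\mathcal B|}.
\]
\end{lemma}
\begin{proof}
For each $B\in\mathcal B$, fix a possibly empty $t$-interpolating set $Z_B\subset e^{-t/2}\Z^2$ within distance one of $B$. Put $p:=\sum_B|Z_B|$. We bound the joint density of the jets of $f$ at these $p$ points.

For $z\in Z_B$, write $G:=g_z^2$ and $w:=(x-z)/\sqrt t$. Multiply each of the three polynomials
\[
G(w)\big(1-\nabla G(0)\cdot w\big),\qquad\sqrt t\,w_1G(w),\qquad\sqrt t\,w_2G(w)
\]
by $e^{-|x-z|^2/2}$. The jets at $z$ of the resulting functions of $x$ form the standard basis of $\R^3$, and their jets vanish on $Z_B\setminus\{z\}$. Each polynomial $\sum c_\alpha w^\alpha$ above has degree at most $t$ and is bounded by $e^{9\eps t}$ on the unit polydisc. By \eqref{eq:series}, the corresponding function $h$ satisfies
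\[
\|h\|_{\mathcal H}^2=\sum_\alpha c_\alpha^2\,\alpha!\,t^{-|\alpha|}\le\sum_\alpha c_\alpha^2\le e^{18\eps t}.
\]
Furthermore, if $A$ is large and $|w|\ge A/2$, then the jet of $h$ at $x$ has norm at most
\[
e^t|w|^{t+1}e^{-t|w|^2/2}\le e^{-t|w|^2/4}.
\]

Let $h_1,\dots,h_{3p}$ be all these functions, and let $k_1,\dots,k_{3p}\in\mathcal H$ represent the corresponding jet coordinates. Put $K:=(\langle k_a,h_b\rangle_{\mathcal H})_{a,b}$. The diagonal submatrices of $K$ belonging to single blocks are identity matrices. If the indices of two blocks differ by $Av$ with $v\in\Z^2\setminus\{0\}$, then the corresponding entries are at most $e^{-ct|v|^2}$. Each block contributes at most $3t^2$ columns. So the absolute row sums of $K-{\rm Id}$ are at most $1/2$, and $|\det K|\ge2^{-3p}$.

The covariance matrix $\Sigma$ of the jets is the Gram matrix of the $k_a$. By the Cauchy--Schwarz inequality for Gram determinants and Hadamard's inequality,
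\[
(\det K)^2\le\det\Sigma\cdot\prod_b\|h_b\|_{\mathcal H}^2.
\]
Hence the joint density is at most $(2e^{9\eps t})^{3p}$. Flatness confines a jet to a set of volume at most $8e^{-2t+9\eps t}$. Therefore, all $p$ points are flat with probability at most $(64e^{-2t+36\eps t})^p$.

There are at most $Cte^t$ points of $e^{-t/2}\Z^2$ within distance one of a block. Summing over all choices of $(Z_B)_{B\in\mathcal B}$, the expectation in the statement is at most
\[
\Big(\sum_{q\ge0}\big(Cte^t\cdot e^{t/4}\cdot64e^{-2t+36\eps t}\big)^q\Big)^{|\mathcal B|}
\le\big(1-e^{-t/4}\big)^{-|\mathcal B|}\le e^{|\mathcal B|}.\qedhere
\]
\end{proof}

We can now prove the main estimate.

\begin{theorem}\label{thm:moments}
Let $M_x$ be the number of nodal domains which meet $U_x$. Then $(M_x)_{x\in\Z^2}$ is tame.
\end{theorem}
\begin{proof}
The number of domains which meet an edge of $U_x$ is at most one more than the number of zeros on that edge. By Lemma~\ref{lem:edges}, it therefore suffices to count the domains contained in $U_x$. Fix $\lambda>0$, a finite set $S\subset\Z^2$, and a large number $t_0$ which will depend only on $\lambda$. We call a domain of height $a$ in $U_x$ \emph{shallow} if
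\[
a\le e^{-t_0}\quad\mbox{and}\quad T_x\le a^{-\eps}.
\]
By Lemma~\ref{lem:bezout} with $t=t_0+\eps^{-1}\log^+T_x$, the number of other domains in $U_x$ is at most $Ct^2\le Ct_0^2+CT_x$. These are controlled by Lemma~\ref{lem:T}.

For $t\in\{t_0,2t_0,4t_0,\dots\}$, let $X_t$ be the number of shallow domains with height in $(e^{-2t},e^{-t}]$ which lie in some $U_x$ with $x\in S$. For each of them, $T_x\le e^{2\eps t}$. Suppose that a block $B$ contains $m\ge1$ of these domains. We apply Proposition~\ref{prop:select}, where $x_0$ is the index of a unit square containing one of them. At the points $x_i$, both $|f|$ and $|\nabla f|$ are at most $e^{-t}$, and the second derivatives nearby are at most $Ce^{2\eps t}$. By Taylor's formula, all points of $Z$ are flat. Consequently,
\[
m\le Ct^{2/3}p_B.
\]
At most $|S|$ blocks contain a square $U_x$ with $x\in S$. Lemma~\ref{lem:cost} and H\"older's inequality over the colors now give
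\[
\E\exp\big(c\,t^{1/3}X_t\big)\le e^{|S|}.
\]
Choose $t_0$ so large that the weights $\theta_t:=2\lambda/(ct^{1/3})$ sum to at most one. By convexity of the exponential,
\[
\E\exp\Big(2\lambda\sum_tX_t\Big)\le\Big(1-\sum_t\theta_t\Big)+\sum_t\theta_t\,\E\exp\big(c\,t^{1/3}X_t\big)\le e^{|S|}.
\]
The Cauchy--Schwarz inequality combines this with the bound for the other domains.
\end{proof}

\section{Large deviations for the nodal count}\label{sec:LDP}

For $K>0$, we call a sequence of events $(E_n)$ \emph{$K$-negligible} if $\limsup_nn^{-2}\log\P(E_n)\le-K$. This upper rate is max-stable: the rate of a finite union is the largest of the individual rates. In particular, finite unions of $K$-negligible sequences are $K$-negligible.

Put $S_n:=\{0,\dots,n-1\}^2$. By Lemma~\ref{lem:T} and Theorem~\ref{thm:moments}, there is $C_K$ such that the events
\begin{equation}\label{eq:total}
\sum_{x\in S_n}T_x^2>C_Kn^2\quad\mbox{and}\quad\sum_{x\in S_n}M_x>C_Kn^2
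\end{equation}
are $K$-negligible.

\subsection{Approximation by independent sums}

\begin{lemma}\label{lem:UI}
For all $\gamma,K>0$ there is $\eta>0$ such that the following event is $K$-negligible: some $S\subset S_n$ with $|S|\le\eta n^2$ satisfies $\sum_{x\in S}M_x>\gamma n^2$.
\end{lemma}
\begin{proof}
Take $\lambda:=(K+2)/\gamma$ in Theorem~\ref{thm:moments}, and choose $\eta$ with $C_\lambda\eta\le1$. For a fixed $S$, the probability is at most $e^{-(K+1)n^2}$. There are at most $2^{n^2}$ choices of $S$.
\end{proof}

We realize the field as $f=q*W$, where $W$ is white noise and $q(x):=\sqrt{2/\pi}\,e^{-|x|^2}$. Fix a smooth cutoff $\chi$ which is supported in $[-1,1]^2$ and equals one near zero. Put $q_R:=q\,\chi(\cdot/R)$ and $f_R:=q_R*W$.

For an integer $m\ge L$, the \emph{cells} are the squares $mz+[0,m]^2$, $z\in\Z^2$, which are contained in $[0,n]^2$. For a cell $B$ and a smooth function $h$, let $N(B,h)$ be the number of components of $\{h\ne0\}$ contained in the interior of $B$. The proof of the next lemma follows the stability argument of \citep{NS09}.

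\begin{lemma}\label{lem:stable}
For all $m\ge L$ and $\beta,K>0$, there is $R$ such that the following event is $K$-negligible: more than $\beta n^2$ cells satisfy $N(B,f)\ne N(B,f_R)$.
\end{lemma}
\begin{proof}
Let $\delta$ be the reciprocal of a large integer. A \emph{face} $F$ of a cell is the cell itself, an edge or a vertex, and $\nabla_F$ denotes the gradient along $F$. We consider three kinds of cells:
\begin{itemize}
\item[(i)] $|f-f_R|>\delta$ or $|\nabla(f-f_R)|>\delta$ somewhere in $B$.
\item[(ii)] $T_x>\delta^{-1/10}$ for some $U_x\subset B$.
\item[(iii)] Some face $F$ contains a point $y\in\delta\Z^2$ with $|f(y)|+|\nabla_Ff(y)|\le C\delta^{9/10}$.
\end{itemize}
Suppose that $B$ is of none of these kinds. As (ii) and (iii) fail, no face $F$ contains a point where $|f|\le\delta$ and $|\nabla_Ff|\le\delta$. As (i) fails too, zero is a regular value of $f+\tau(f_R-f)$ on every face, for all $\tau\in[0,1]$. By Thom's isotopy lemma \citep[Part I, Section 1.5]{GM}, the zero sets of $f$ and $f_R$ in $B$ are related by an isotopy which preserves the faces. Hence $N(B,f)=N(B,f_R)$. It remains to show that, outside a $K$-negligible event, there are at most $\beta n^2/3$ cells of each kind.

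For (ii), this follows from \eqref{eq:total} if $\delta$ is small.

For (iii), a face of dimension $i\le2$ contains at most $C_m\delta^{-i}$ points of $\delta\Z^2$. The condition at one such point confines $i+1$ jet coordinates to a set of volume at most $C\delta^{9(i+1)/10}$. By Lemma~\ref{lem:jets}, any $p$ given cells at mutual distance at least $L$ are all of this kind with probability at most $(C_m\delta^{7/10})^p$. Every family of cells has a subfamily with this separation which contains at least a quarter of its members. So the probability of more than $\beta n^2/3$ such cells is at most
\[
2^{n^2}\big(C_m\delta^{7/10}\big)^{\beta n^2/12},
\]
which is at most $e^{-Kn^2}$ for small $\delta$. We fix $\delta$ accordingly.

For (i), let $Q$ be the squared $H^3((0,n)^2)$-norm of $f-f_R$. By the Sobolev embedding, there are at most $C_m\delta^{-2}Q$ cells of this kind. As a quadratic form in $W$, the variable $Q$ has operator norm at most $\sigma_R$ and mean at most $\sigma_Rn^2$, where
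\[
\sigma_R:=\sum_{|\alpha|\le3}\big(\|\partial^\alpha(q-q_R)\|_{L^1}^2+\|\partial^\alpha(q-q_R)\|_{L^2}^2\big).
\]
By \eqref{eq:quad}, $\P(Q>bn^2)\le\exp\big(n^2(\frac12-\frac b{4\sigma_R})\big)$ for every $b>0$. Since $\sigma_R\to0$, the claim follows for large $R$.
\end{proof}

\begin{proposition}\label{prop:iid}
For all $\gamma,K>0$, there are $\ell\in\N$ and bounded i.i.d.\ random variables $(Y_z)_{z\in\Z^2}$ such that the event $|N_n/n^2-A_n|>\gamma$ is $K$-negligible, where
\[
A_n:=\frac1{n^2}\sum_{z\in S_{\lfloor n/\ell\rfloor}}Y_z.
\]
\end{proposition}
\begin{proof}
Take $\eta$ from Lemma~\ref{lem:UI} for $\gamma/4$ and $K$. Choose $m\ge L$ so that, for large $n$, at most $\eta n^2$ of the squares $U_x$ with $x\in S_n$ fail to lie in the interior of a cell. A domain in $(0,n)^2$ which is not contained in the interior of a cell meets one of these squares. Thus, outside a $K$-negligible event,
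\[
0\le N_n-\sum_BN(B,f)\le\gamma n^2/4.
\]

Put $H:=2m^2C_K/\eta$. Outside the events \eqref{eq:total}, the cells with $N(B,f)>H$ contain at most $\eta n^2/2$ unit squares. Take $R$ from Lemma~\ref{lem:stable} for $\beta:=\min\{\eta/(2m^2),\gamma/(4H)\}$. Outside a $K$-negligible event, the cells with $N(B,f)>H$ or $N(B,f)\ne N(B,f_R)$ then contain at most $\eta n^2$ unit squares in total. Lemma~\ref{lem:UI} gives
\[
\sum_B\big|N(B,f)-\min\{N(B,f_R),H\}\big|\le\gamma n^2/4+H\beta n^2\le\gamma n^2/2.
\]

Finally, let $\ell$ be a multiple of $m$. Let $Y_z$ be the sum of $\min\{N(B,f_R),H\}$ over those squares $B$ of the $m$-grid which lie in the tile $\ell z+[0,\ell]^2$, at distance at least $R$ from its boundary. Each $Y_z$ depends only on the white noise in its tile, so the $Y_z$ are bounded and i.i.d. If $\ell$ is large, the cells omitted from $A_n$ contribute at most $\gamma n^2/4$ for all large $n$.
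\end{proof}

\subsection{The large deviation principle}

By Cram\'er's theorem, each sequence $(A_n)$ in Proposition~\ref{prop:iid} satisfies an LDP at speed $n^2$. Its rate function is convex, has compact sublevel sets, and has exactly one zero. We transfer these properties to $N_n$ in the manner of exponentially good approximations \citep[Section 4.2.2]{DZ}. We work with the concentration functions $\underline J,\overline J$ and their local rates
\[
\underline I(x):=-\lim_{\delta\downarrow0}\underline J_{(x-\delta,x+\delta)}\quad\mbox{and}\quad
\overline I(x):=-\lim_{\delta\downarrow0}\overline J_{(x-\delta,x+\delta)},
\]
as in \citep[Sections 3 and 5]{KZ}.

\begin{theorem}\label{thm:LDP}
The sequence $(N_n/n^2)$ satisfies the LDP \eqref{eq:LDP} with the rate function $I:=\underline I=\overline I$. This function is convex, has compact sublevel sets, and vanishes only at $\cns$.
\end{theorem}
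\begin{proof}
Clearly, $\overline I\le\underline I$. Let $x_1,x_2$ be points where $\overline I$ is finite, and let $\theta\in[0,1]$. Put
\[
x:=\theta x_1+(1-\theta)x_2\quad\mbox{and}\quad\kappa:=\theta\overline I(x_1)+(1-\theta)\overline I(x_2).
\]
Fix $\gamma>0$ and $K>\max_i\overline I(x_i)$. Let $(A_n)$ be as in Proposition~\ref{prop:iid}, with rate function $I_*$. By max-stability and Cram\'er's upper bound,
\[
-\overline I(x_i)\le\overline J_{(x_i-\gamma,x_i+\gamma)}\le\max\Big\{-\min_{|y-x_i|\le2\gamma}I_*(y),\,-K\Big\}.
\]
So there are points $y_1,y_2$ with
\begin{equation}\label{eq:yi}
|y_i-x_i|\le2\gamma\quad\mbox{and}\quad I_*(y_i)\le\overline I(x_i).
\end{equation}
The convexity of $I_*$ and Cram\'er's lower bound give $\P(|A_n-x|<3\gamma)\ge e^{-(\kappa+o(1))n^2}$. Since $\kappa<K$, it follows that $\underline J_{(x-4\gamma,x+4\gamma)}\ge-\kappa$. Letting $\gamma\downarrow0$, we obtain $\underline I(x)\le\kappa$. Taking $x_1=x_2$ shows that $\underline I=\overline I$, and the general case shows that this function is convex.

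Equality of the two local rates implies the lower bound for open sets and the upper bound for compact sets \citep[Theorem 4.1.11]{DZ}. Since $N_n\le\sum_{x\in S_n}M_x$, the sequence is exponentially tight by \eqref{eq:total}. This gives the full LDP and the compactness of the sublevel sets \citep[Lemma 1.2.18]{DZ}. In particular, $I$ has a zero.

If $I(x_1)=I(x_2)=0$, then $y_1=y_2$ in \eqref{eq:yi}, because $I_*$ has only one zero. Hence $|x_1-x_2|\le4\gamma$ for every $\gamma>0$. So the zero of $I$ is unique, and $N_n/n^2$ converges to it in probability. It therefore equals $\cns$.
\end{proof}

\begin{corollary}
For every $\gamma>0$ there is $c_\gamma>0$ such that
\[
\P\big(|N_n/n^2-\cns|\ge\gamma\big)\le e^{-c_\gamma n^2}\quad\mbox{for all large }n.
\]
\end{corollary}
\begin{proof}
The infimum of $I$ over $\{x\colon|x-\cns|\ge\gamma\}$ is positive, since $I$ has compact sublevel sets and no zero in this closed set.
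\end{proof}

\section{The rate function}\label{sec:rate}

It remains to show that $n^2$ is the exact speed for every deviation.

\begin{theorem}\label{thm:rate}
The limit $\Lambda(\lambda)=\lim_nn^{-2}\log\E e^{\lambda N_n}$ exists and is finite for every $\lambda\in\R$, and
\[
I(x)=\sup_{\lambda\in\R}\{\lambda x-\Lambda(\lambda)\}\quad\mbox{for all }x\in\R.
\]
Moreover, $I$ is finite and continuous on $[0,\infty)$, and $I(x)/x\to\infty$ as $x\to\infty$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:moments} provides the moment condition in Varadhan's lemma \citep[Theorem 4.3.1]{DZ}. Hence $\Lambda(\lambda)$ exists, is finite, and equals $\sup_x\{\lambda x-I(x)\}$. The formula for $I$ follows from convexity and lower semicontinuity. The inequality $I(x)\ge\lambda x-\Lambda(\lambda)$ for all $\lambda$ gives the superlinear growth.

For finiteness we use the barrier method of \citep{NS09}. Choose $b>0$ with $\P(\sup_{U_0}|f|\le b)\ge1/2$. By Royen's theorem \citep{Roy}, symmetric convex events are positively correlated under centered Gaussian measures. So $\P(\sup_{[0,n]^2}|f|\le b)\ge2^{-n^2}$. By symmetry and the Cameron--Martin formula,
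\[
\P\Big(\sup_{[0,n]^2}|f-h|\le b\Big)\ge2^{-n^2}e^{-\|h\|_{\mathcal H}^2/2}\quad\mbox{for all }h\in\mathcal H.
\]
We take $h(x):=10b\,e^{-|x|^2/n^2}\psi(x)$, where either $\psi=1$ or
\[
\psi(x)=-1-\cos(2\pi jx_1)-\cos(2\pi jx_2)\quad\mbox{with }j\in\N.
\]
Since $\|h\|^2_{\mathcal H}$ is a constant multiple of $\int|\hat h(\xi)|^2e^{|\xi|^2/2}\,d\xi$, we have $\|h\|_{\mathcal H}^2\le C_\psi n^2$ for $n\ge2$. Note that $10e^{-|x|^2/n^2}>1$ on $[0,n]^2$.

In the first case, the event above forces $f>0$ on $[0,n]^2$, and so $N_n=0$. In the second case, it forces $f$ to be negative on the boundary and positive at the center of every square of the grid $j^{-1}\Z^2$ in $[0,n]^2$. Then $N_n\ge j^2n^2$. By the upper bound in \eqref{eq:LDP}, $I$ is finite at zero and at arbitrarily large points. Being convex and lower semicontinuous, it is finite and continuous on $[0,\infty)$.
\end{proof}

\begin{remark}
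Our results are restricted to the plane. The essential use of the dimension is in Lemma~\ref{lem:rank}. In $d$ variables, its proof gives $m\le C\min\{t^{d-1}p^{1/d},p^d\}$, whereas Theorem~\ref{thm:moments} would follow from $m\le Ct^{1-c}p$. We do not know whether the latter bound holds for $d\ge3$. Monochromatic random waves, for which the natural speed is the side length, are not covered either.
\end{remark}

\end{document}
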